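\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bn}{\mathbf n}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Haf}{\operatorname{Haf}}

\title{\bf Sharpness of the phase transition for the long-range XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the XY model on $\Z^d$ with couplings of order $\|x-y\|^{-d-\alpha}$ has a sharp phase transition whenever $d\geq1$ and $0<\alpha<1$: long-range order holds at every inverse temperature above the point $\beta_c$ where the susceptibility diverges. Quantitatively, there is a finite exponent $p$ for which the susceptibility and the order parameter obey
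\[
\chi(\beta_c-\varepsilon)\leq C\varepsilon^{-p}\qquad\text{and}\qquad m(\beta_c+\varepsilon)\geq c\,\varepsilon^{p}.
\]
In one dimension this covers every $\alpha$ for which the model orders, including the regime $1/2<\alpha<1$ below the upper critical dimension. The main step is to bound the temperature derivative of the two-point function from below by the effective resistance of a double random current, and to show that this resistance grows polynomially.
\end{abstract}

\section{Introduction}

This paper concerns the \emph{sharpness} of the phase transition in a spin system with a continuous symmetry. A ferromagnet has two natural critical points, one where the susceptibility becomes infinite and one where long-range order appears, and its transition is called sharp if they coincide. For the Ising model, Aizenman, Barsky, and Fern\'andez \cite{ABF} proved that this is so for every translation-invariant summable interaction; see also \cite{DCT}. Subcritical sharpness has since been established for Potts models \cite{DRT} and for a wide class of real-valued spins \cite{PV}.

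No theorem of this generality can hold for the XY model, whose spins lie on the unit circle. The nearest-neighbour model on $\Z^2$ never orders \cite{MW}, but has infinite susceptibility throughout its low-temperature Berezinskii--Kosterlitz--Thouless (BKT) phase \cite{FS,vEL}. A proof of sharpness must therefore use the geometry of the interaction, which the differential inequalities of \cite{ABF,DCT,DRT} do not see. To our knowledge, sharpness has not previously been proven for any XY model below its upper critical dimension.

The simplest such model that does order is the one-dimensional chain with couplings $|x-y|^{-1-\alpha}$ and $1/2<\alpha<1$. The chain has long-range order at low temperature when $0<\alpha<1$ \cite{KP,FILS} and at no temperature when $\alpha\geq1$ \cite{Simon}. The renormalization group calculations of Fisher, Ma, and Nickel \cite{FMN} and Kosterlitz \cite{Kos} predict a single critical point with power-law singularities, having mean-field exponents for $\alpha<1/2$ but not for $\alpha>1/2$. Several of the predicted exponents have been computed rigorously by Slade \cite{Slade} and by Lohmann, Slade, and Wallace \cite{LSW} for weakly coupled $|\varphi|^4$ models slightly below the upper critical dimension. For spread-out finite-range XY models in dimensions $d>4$, mean-field behaviour was recently obtained by Duminil-Copin, Markar, Panis, and Slade \cite{DMPS}. These works need a small parameter and describe the critical point from the high-temperature side, so that they leave open whether order sets in immediately beyond it.

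\subsection{The model}

Fix $d\geq 1$ and $0<\alpha<1$. Write $\|\cdot\|$ for the $\ell^\infty$ norm on $\Z^d$, and set $\langle x\rangle=1\vee\|x\|$ and $B(r)=\{x:\|x\|\leq r\}$. Throughout the paper $J:\Z^d\to[0,\infty)$ satisfies $J(0)=0$, $J(x)=J(-x)$, and
\begin{equation}\label{eq:J}
c_J\|x\|^{-d-\alpha}\leq J(x)\leq C_J\|x\|^{-d-\alpha}\qquad\text{for all }x\neq0,
\end{equation}
where $c_J$ and $C_J$ are positive constants. We do not assume reflection positivity.

Given a finite set $V$ and a symmetric matrix $K:V^2\to[0,\infty)$ vanishing on the diagonal, the \textbf{XY model} with couplings $K$ is the law of the spins $\sigma_x=e^{i\theta_x}$ when $\theta\in[0,2\pi)^V$ has density proportional to
\[
\exp\Bigl[\sum_{\{u,v\}\subseteq V}K_{uv}\cos(\theta_u-\theta_v)\Bigr].
\]
We denote expectations by $\langle\cdot\rangle_K$ and the \textbf{two-point function} by $G_K(x,y)=\langle\bar\sigma_x\sigma_y\rangle_K$. When $V=\Lambda\subset\Z^d$ and $K_{uv}=\beta J(v-u)$ we write $G_{\beta,\Lambda}$ instead. This increases to a limit $G_\beta(x,y)=G_\beta(y-x)$ as $\Lambda\uparrow\Z^d$. With $\Lambda_n=\{0,\ldots,2^n-1\}^d$, the \textbf{susceptibility} $\chi$ and the \textbf{order parameter} $m\geq 0$ are given by
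\[
\chi(\beta)=\sum_{x\in\Z^d}G_\beta(x),\qquad m(\beta)^2=\liminf_{n\to\infty}\frac1{|\Lambda_n|^2}\sum_{x,y\in\Lambda_n}G_{\beta,\Lambda_n}(x,y).
\]
The model has \textbf{long-range order} if $m(\beta)>0$. We define the critical point by $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$; it belongs to $(0,\infty)$.

\subsection{Our results}

Our main theorem states that the transition is sharp, with power-law bounds on both sides of the critical point.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $0<\alpha<1$, and let $J$ satisfy \eqref{eq:J}. Then $m(\beta)>0$ if and only if $\beta>\beta_c$. Moreover, there are positive constants $c$, $C$, and $p$ such that
\begin{align}
\chi(\beta)\leq \frac{C}{(\beta_c-\beta)^{p}}\quad\text{and}\quad G_\beta(x)&\leq \frac{C}{(\beta_c-\beta)^{p}}\langle x\rangle^{-d-\alpha}&&\text{for all $0<\beta<\beta_c$ and $x\in\Z^d$,}\label{eq:sub}\\
m(\beta)&\geq c(\beta-\beta_c)^p&&\text{for all $\beta_c<\beta\leq2\beta_c$.}\label{eq:super}
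\end{align}
\end{theorem}

Thus there is neither an intermediate phase nor an essential singularity of the susceptibility of the kind seen at a BKT transition. Above the upper critical dimension, the proof also identifies the susceptibility exponent without any small parameter.

\begin{theorem}\label{thm:mf}
In the setting of Theorem~\ref{thm:main}, suppose in addition that $\alpha<d/2$. Then $(\beta_c-\beta)\chi(\beta)$ is bounded above and below by positive constants on $(0,\beta_c)$.
\end{theorem}

\noindent\textbf{About the proof.} Finite-size criteria reduce the problem to showing that the two-point function in a large box responds strongly to a small change of $\beta$. For $\alpha<d/2$ this follows from a diagrammatic estimate, but the relevant diagram diverges when $d=1$ and $\alpha\geq1/2$. We use instead the inequality
\begin{equation}\label{eq:intro}
\beta\frac{d}{d\beta}\log G_{\beta,\Lambda}(x,y)\geq\E_{x,y}\bigl[\cR(x\leftrightarrow y;\cN)\bigr],
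\end{equation}
valid on every finite weighted graph, where $\cR$ is effective resistance and $\cN$ is the multigraph of a double random current with sources $x$ and $y$. Near criticality in one dimension, $\cN$ joins $u$ to $v$ with probability at most about $J(v-u)G_\beta(u,v)\approx|u-v|^{-2}$, \emph{whatever the value of $\alpha$}. Ding, Fan, and Huang \cite{DFH} showed that \emph{independent} percolation with these probabilities has polynomially large resistances. The edges of $\cN$ are strongly dependent, and we prove a resistance bound that needs only upper bounds on their joint moments.

\begin{remark}
The exponent $p$ produced by the proof is far from optimal. When $d\geq2$ we do not treat $\alpha\geq1$, and in particular we do not settle sharpness for the nearest-neighbour model on $\Z^3$.
\end{remark}

\section{Proof}

We write $\preceq$ and $\succeq$ for inequalities that hold up to a positive factor depending only on $d$, $\alpha$, and $J$. All named constants depend only on these data.

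\subsection{Correlation inequalities}

Ginibre's inequalities \cite{Gin} state that for all non-negative couplings and all $a,b\in\Z^V$,
\[
\langle\cos(a\cdot\theta)\rangle_K\geq0\qquad\text{and}\qquad\Cov_K\bigl(\cos(a\cdot\theta),\cos(b\cdot\theta)\bigr)\geq0.
\]
Hence the expectation of any monomial in the spins and their conjugates is non-negative and non-decreasing in $K$. We also need versions of the Lieb--Rivasseau inequality \cite{Lieb,Riv}, the Gaussian inequality \cite{Bri,BFS}, and the tree diagram bound \cite{Aiz,Fro}. These are classical. To have them in the exact forms we use, we derive them from the random walk expansion of Brydges, Fr\"ohlich, and Spencer \cite{BFS}.

\begin{lemma}\label{lem:classical}
Let $V$ be finite, let $G=G_K$, and let $\widehat G=G+GK$.
\begin{enumerate}
\item[(i)] If $0\leq K'\leq K$ then $G_K\leq G_{K'}+G_{K'}(K-K')G_K$ entrywise.
\item[(ii)] $\langle\prod_{i=1}^k\bar\sigma_{x_i}\sigma_{y_i}\rangle_K\leq\sum_{\pi}\prod_{i=1}^kG(x_i,y_{\pi(i)})$, where the sum is over permutations.
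\item[(iii)] For all $x,y,u,v\in V$, not necessarily distinct,
\[
\Cov_K\bigl(\cos(\theta_x-\theta_y),\cos(\theta_u-\theta_v)\bigr)\geq\tfrac12G(x,u)G(y,v)-4\sum_{w}\widehat G(x,w)\widehat G(y,w)\widehat G(u,w)\widehat G(v,w).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho\in[0,1]^V$ let $\varphi_x=\sqrt{\rho_x}\sigma_x$, and let $[F]_\rho$ be the average of $F\exp(\frac12\sum_{u,v}K_{uv}\varphi_u\bar\varphi_v)$ over independent uniform angles. Set $Z_K(\rho)=[1]_\rho$ and $\langle F\rangle^\rho=[F]_\rho/Z_K(\rho)$, and put $[F]_\rho=0$ if $\rho$ has a negative entry. Ginibre's inequalities give $0\leq\langle F\rangle^\rho\leq\langle F\rangle^1$ for every monomial $F$ in $\varphi$ and $\bar\varphi$. Differentiating in $K$, it follows that $Z_K(\rho)/Z_K(1)$ is non-increasing in $K$.

Let $\partial_x=\partial/\partial\varphi_x$. The average of $\bar\varphi_xF$ over the circle $|\varphi_x|^2=\rho_x$ equals the integral over $t\in[0,\rho_x]$ of the average of $\partial_xF$ over the circle $|\varphi_x|^2=t$, as one checks on monomials. Therefore
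\[
[\bar\varphi_xF]_\rho=\int_0^\infty\Bigl([\partial_xF]_{\rho-t\delta_x}+\frac12\sum_vK_{xv}[\bar\varphi_vF]_{\rho-t\delta_x}\Bigr)dt.
\]
Let $\mu_{x,y}$ be the measure that gives a walk $x=x_0,\ldots,x_k=y$ with holding times $t_0,\ldots,t_k$ the weight $\prod_{i=1}^k(K_{x_{i-1}x_i}/2)\,dt_0\cdots dt_k$, and let $\tau_w$ be the total time the walk spends at $w$. Iterating the last identity gives
\begin{equation}\label{eq:BFS}
[\bar\varphi_xF]_\rho=\sum_y\int[\partial_yF]_{\rho-\tau}\,d\mu_{x,y},
\end{equation}
the remainder after $k$ steps being $O(C^k/k!)$ since the total time is at most $|V|$. In particular, the measure $d\lambda_{x,y}=Z_K(1-\tau)Z_K(1)^{-1}d\mu_{x,y}$ has mass $G(x,y)$, and
\begin{equation}\label{eq:BFS2}
\langle\bar\sigma_xF\rangle_K=\sum_y\int\langle\partial_yF\rangle^{1-\tau}d\lambda_{x,y}\leq\sum_yG(x,y)\langle\partial_yF\rangle_K
\end{equation}
for monomials $F$. This gives (ii) by induction.

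For (i), write the weight of each step as $K'/2+(K-K')/2$ and cut the walk at its first step $(u,v)$ of the second kind, if there is one. By \eqref{eq:BFS}, integrating out the remainder of the walk produces $Z_K(1-\tau)\langle\bar\varphi_v\varphi_y\rangle^{1-\tau}\leq Z_K(1-\tau)G_K(v,y)$, where $\tau$ now refers to the initial segment. The claim follows since $Z_K(1-\tau)/Z_K(1)\leq Z_{K'}(1-\tau)/Z_{K'}(1)$.

For (iii), apply (i) with $K'_{ab}=K_{ab}\sqrt{(1-\tau_a)(1-\tau_b)}$. Since $1-\sqrt{(1-\tau_a)(1-\tau_b)}\leq\tau_a+\tau_b$, we obtain
\[
G(u,v)-\langle\bar\varphi_v\varphi_u\rangle^{1-\tau}\leq(\tau_u+\tau_v)G(u,v)+\sum_{a,b}G(u,a)K_{ab}(\tau_a+\tau_b)G(b,v)\leq2\sum_w\tau_w\widehat G(u,w)\widehat G(v,w).
\]
Cutting a walk at a time when it is at $w$ and using \eqref{eq:BFS} shows that $\int\tau_w\,d\lambda_{x,y}\leq G(x,w)G(w,y)$. The equality in \eqref{eq:BFS2} now gives
\[
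\langle\bar\sigma_x\sigma_y\bar\sigma_v\sigma_u\rangle_K\geq G(x,y)G(u,v)+G(x,u)G(y,v)-4\sum_w\widehat G(x,w)\widehat G(y,w)\widehat G(u,w)\widehat G(v,w).
\]
Averaging this with the same inequality for $u$ and $v$ interchanged proves (iii).
\end{proof}

\subsection{Finite-size criteria}

The quantity that we follow from scale to scale is
\[
T_n(\beta)=2^{-(d+\alpha)n}\sum_{x,y\in\Lambda_n}G_{\beta,\Lambda_n}(x,y),
\]
which is smooth and non-decreasing in $\beta$. Our aim in this section is to show that a single large or small value of $T_n$ determines the phase.

\begin{prop}\label{prop:criteria}
There are positive constants $a$ and $A$ with the following properties.
\begin{enumerate}
\item[(i)] If $n\geq0$ and $\beta T_n(\beta)\geq A$ then $m(\beta)^2\geq\frac12 2^{-(d-\alpha)n}T_n(\beta)$.
\item[(ii)] If $n\geq2$ and $\beta T_n(\beta)\leq a$ then $\chi(\beta)\preceq2^{\alpha n}T_n(\beta)$ and $G_\beta(x)\preceq(2^n/\langle x\rangle)^{d+\alpha}$ for all $x$.
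\end{enumerate}
\end{prop}

Since $\chi(\beta)<\infty$ forces $m(\beta)=0$, the continuity of $T_n$ gives the following consequence.

\begin{corollary}\label{cor:critical}
We have $0<\beta_c<\infty$. Moreover, $\beta_cT_n(\beta_c)\leq A$ for all $n\geq0$ and $\beta_cT_n(\beta_c)\geq a$ for all $n\geq2$. In particular, $m(\beta_c)=0$.
\end{corollary}

Part (i) is proven by a block recursion of the type introduced by Dyson \cite{Dyson} and applied to rotators by Kunz and Pfister \cite{KP}. Such recursions were used to bound critical quantities in hierarchical percolation by Hutchcroft \cite{H21}.

\begin{proof}[Proof of Proposition~\ref{prop:criteria}(i)]
Starting from $Q_0=\{0\}$, double the sides of a box one at a time in cyclic order. This produces boxes $Q_j$ with $Q_{dn}=\Lambda_n$ such that $Q_{j+1}$ is the union of two translates of $Q_j$. By \eqref{eq:J}, all couplings between these two halves are at least $k_j:=c\beta2^{-(1+\alpha/d)j}$ for a constant $c>0$. Let $S_j=\sum_{x,y\in Q_j}G_{\beta,Q_j}(x,y)$ and $s_j=k_jS_j$, so that $s_{dn}=c\beta T_n$.

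Let $X$ and $X'$ be independent copies of the total spin of the model on $Q_j$, and let $F(k)=\log\E\exp(k\operatorname{Re}X\bar X')$. Lowering all couplings between the halves to $k_j$ and using Ginibre's inequalities and the convexity of $F$, we find that
\[
S_{j+1}\geq2S_j+2F'(k_j)\geq2S_j+2F(k_j)/k_j.
\]
Rotation invariance and Jensen's inequality give
\[
e^{F(k_j)}=\sum_{l\geq0}\frac{(k_j/2)^{2l}}{(l!)^2}\bigl(\E|X|^{2l}\bigr)^2\geq\sum_{l\geq0}\frac{(s_j/2)^{2l}}{(l!)^2}=\frac1\pi\int_0^\pi e^{s_j\cos t}\,dt.
\]
If $s_j\geq1$, restricting the integral to $t\leq s_j^{-1/2}$ shows that $F(k_j)\geq s_j-\frac12-\log(\pi\sqrt{s_j})\geq s_j-2\sqrt{s_j}$. In this case
\[
S_{j+1}\geq4(1-s_j^{-1/2})S_j\qquad\text{and}\qquad s_{j+1}\geq2^{1-\alpha/d}(1-s_j^{-1/2})s_j.
\]
If $s_{dn}$ exceeds a large enough constant then, by induction, $s_{j+1}\geq2^{(1-\alpha/d)/2}s_j$ for all $j\geq dn$, and $\sum_{j\geq dn}s_j^{-1/2}\leq1/2$. Hence $4^{-j}S_j\geq\frac12 4^{-dn}S_{dn}$ for all $j\geq dn$, which is the claim.
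\end{proof}

We prove part (ii) through a lemma that also applies to truncated interactions. For $r\in(0,\infty]$ let $J^r=J\mathbf 1_{B(r)}$, and let $G^r_\beta$ be the infinite-volume two-point function with couplings $\beta J^r$.

\begin{lemma}[Domination by a killed walk]\label{lem:killed}
There is a constant $a>0$ such that the following holds. Suppose that $n\geq2$ and $\beta T_n(\beta)(1\wedge2^{-n}r)^{1-\alpha}\leq a$. Then
\[
G^r_\beta\leq\sum_{k\geq0}\pi^{*k}*h,
\]
where $h:\Z^d\to[0,1]$ is supported on $B(2^{n-2})$ and has $\|h\|_1\leq2^{d+\alpha n}T_n(\beta)$, and where $0\leq\pi\leq\beta h*J^r$ and $\|\pi\|_1\leq1/2$.
\end{lemma}

\begin{proof}
Let $R=2^{n-2}$ and $h=G_{\beta,B(R)}(0,\cdot)$. The box $\Lambda_n$ contains $2^{d(n-1)}$ translates of $B(R)$, which gives the bound on $\|h\|_1$. For $1\leq s\leq R$ let
\[
\pi_s(v)=\beta\mathbf 1(v\notin B(s))\sum_{u\in B(s)}h(u)J^r(v-u).
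\]
A given pair $(u,v)$ contributes for at most $R\wedge\|v-u\|$ values of $s$. Since $\alpha<1$, it follows that
\[
\frac1R\sum_{s=1}^R\|\pi_s\|_1\leq\beta\|h\|_1\sum_wJ^r(w)\Bigl(1\wedge\frac{\|w\|}R\Bigr)\preceq\beta T_n(\beta)(1\wedge2^{-n}r)^{1-\alpha}.
\]
If $a$ is small, some $\pi=\pi_s$ therefore has mass at most $1/2$. Lemma~\ref{lem:classical}(i), with $K'$ the restriction of the couplings to $B(s)$, gives $G^r_\beta\leq h+\pi*G^r_\beta$. We conclude by iterating and using that $G_\beta^r\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criteria}(ii)]
Apply Lemma~\ref{lem:killed} with $r=\infty$. Then $\chi(\beta)\leq2\|h\|_1$. For the pointwise bound, let $R=2^{n-2}$ and note that $\|h\|_1\preceq R^d$ and that $\pi(v)\preceq R^\alpha\|v\|^{-d-\alpha}$ when $\|v\|\geq2R$. If $k\geq1$ and $\|x\|\geq4kR$, then in every term of $\pi^{*k}*h(x)$ one of the $k$ steps of $\pi$ has length at least $\|x\|/2k$. Thus
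\[
\pi^{*k}*h(x)\preceq k2^{-k}(kR/\langle x\rangle)^{d+\alpha}.
\]
This also holds when $\|x\|<4kR$, as the left side is at most $2^{-k}$. Summing over $k$ and adding $h(x)\leq(R/\langle x\rangle)^{d+\alpha}$ completes the proof.
\end{proof}

\subsection{Upper bounds on the two-point function}

Define
\[
n^*(\beta)=\inf\{n\geq0:\beta T_n(\beta)>A\}.
\]
This is non-increasing in $\beta$ and infinite for $\beta\leq\beta_c$. By Corollary~\ref{cor:critical} and monotonicity,
\begin{equation}\label{eq:Tbound}
T_n(\beta)\leq A/\beta_c\qquad\text{for all $\beta>0$ and $n<n^*(\beta)$.}
\end{equation}
Fix $n_0\geq2$ with $2^{-(1-\alpha)n_0}A\leq a$. We call a pair $(\beta,n)$ \textbf{admissible} if $0<\beta\leq2\beta_c$ and $n+n_0<n^*(\beta)$.

\begin{prop}\label{prop:pointwise}
If $(\beta,n)$ is admissible then $G_{\beta,\Lambda_n}(x,y)\preceq\langle x-y\rangle^{-d+\alpha}$ for all $x,y\in\Lambda_n$.
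\end{prop}

The proof restores the long couplings one scale at a time, as is done for percolation in \cite{H21,H24}.

\begin{proof}
Write $G_k=G_\beta^{2^k}$, so that $G_{-1}=\delta_0$ and $G_{\beta,\Lambda_n}(x,y)\leq G_n(y-x)$. For $0\leq k\leq n$, Lemma~\ref{lem:killed} applies at scale $k+n_0$ with $r=2^k$. The resulting $h$ and $\pi$ are supported on $B(2^{k+n_0})$, so by \eqref{eq:Tbound} there is a constant $c>0$ such that
\[
\sum_xG_k(x)\exp\bigl(c2^{-k}\|x\|\bigr)\preceq2^{\alpha k}.
\]
The function $J^{2^k}-J^{2^{k-1}}$ is supported on $B(2^k)$ and is $\preceq2^{-(d+\alpha)k}$. Lemma~\ref{lem:classical}(i) therefore yields
\[
G_k(x)-G_{k-1}(x)\leq\beta\,G_k*(J^{2^k}-J^{2^{k-1}})*G_k(x)\preceq2^{-(d-\alpha)k}\exp\bigl(-c2^{-k}\|x\|\bigr),
\]
and the sum of the right side over $k\geq0$ is $\preceq\langle x\rangle^{-d+\alpha}$.
\end{proof}

What remains is to show that $T_n$ crosses the window between the two criteria quickly. The following estimate is the core of the paper.

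\begin{prop}\label{prop:derivative}
There are constants $\kappa>0$ and $n_1\geq2$ such that $T_n'(\beta)\succeq2^{\kappa n}$ whenever $(\beta,n)$ is admissible, $n\geq n_1$, and $\beta T_n(\beta)\geq a$. If $\alpha<d/2$ then we may take $\kappa=\alpha$.
\end{prop}

We treat $d=1$ in Sections~\ref{sec:flow}--\ref{sec:resistance} and $\alpha<d/2$ in Section~\ref{sec:mf}. As $\alpha<1$, these cases are exhaustive.

\subsection{The derivative and effective resistance}\label{sec:flow}

Let $V$ and $K$ be arbitrary. A \textbf{current} $\bn$ assigns a non-negative integer to each ordered pair of distinct vertices. Its weight and divergence are
\[
w(\bn)=\prod_{(u,v)}\frac{(K_{uv}/2)^{\bn_{uv}}}{\bn_{uv}!}\qquad\text{and}\qquad\partial\bn(u)=\sum_v(\bn_{uv}-\bn_{vu}).
\]
For $b\in\Z^V$ let $Z^b=\sum_{\partial\bn=b}w(\bn)$. Expanding the Gibbs weight as a power series shows that $\langle\cos(b\cdot\theta)\rangle_K=Z^b/Z^0$.

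Suppose that $G_K(x,y)>0$. Under $\P_{x,y}$, let $\bn$ and $\bn'$ be independent currents with laws proportional to $w$, subject to $\partial\bn=\delta_x-\delta_y$ and $\partial\bn'=0$. The \textbf{double current} $\cN$ is the undirected multigraph with $\cN_{uv}=\bn_{uv}+\bn_{vu}+\bn'_{uv}+\bn'_{vu}$ edges between $u$ and $v$, each of unit conductance.

\begin{prop}\label{prop:flow}
If $K=\beta K^0$ for a fixed matrix $K^0$ and $G_K(x,y)>0$, then
\[
\beta\frac d{d\beta}\log G_K(x,y)\geq\E_{x,y}\bigl[\cR(x\leftrightarrow y;\cN)\bigr].
\]
\end{prop}

Double currents for the XY model were studied in \cite{vEL}. The passage below from two currents to their sum and difference is the device behind Tokushige's graphical proof of Ginibre's inequality \cite{Tok}, and the resulting conditional independence is also used in \cite{Short}.

\begin{proof}
Label the parallel edges of $\cN$. Give each edge a direction and a colour, uniformly at random subject to the red edges forming $\bn$ and the blue edges forming $\bn'$. There are $\prod_{\{u,v\}}\cN_{uv}!/(\bn_{uv}!\,\bn_{vu}!\,\bn'_{uv}!\,\bn'_{vu}!)$ ways to do so. Each decorated multigraph thus has probability proportional to $\prod_{\{u,v\}}(K_{uv}/2)^{\cN_{uv}}/\cN_{uv}!$. Consequently, given $\cN$, the decoration is uniform among those with red divergence $\delta_x-\delta_y$ and blue divergence $0$.

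Let $o$ be the orientation of $\cN$ given by the directions, and let $o'$ be obtained from $o$ by reversing the blue edges. This is a bijection from the allowed decorations onto \emph{all} pairs of orientations of $\cN$ with divergence $\delta_x-\delta_y$, whose inverse colours an edge red when $o$ and $o'$ agree on it. Hence $o$ and $o'$ are independent and identically distributed given $\cN$.

Encode orientations by signs $o_e\in\{\pm1\}$ relative to a reference orientation, so that $o_eo'_e$ is $1$ on red edges and $-1$ on blue edges. Since $w(\bn)$ is proportional to $\beta^{|\bn|}$, where $|\bn|=\sum\bn_{uv}$, we have
\[
\beta\frac d{d\beta}\log G_K(x,y)=\E_{x,y}\bigl[|\bn|-|\bn'|\bigr]=\E_{x,y}\sum_{e\in\cN}o_eo'_e=\E_{x,y}\sum_{e\in\cN}\E_{x,y}[o_e\mid\cN]^2.
\]
The function $e\mapsto\E_{x,y}[o_e\mid\cN]$ is a unit flow from $x$ to $y$ in $\cN$. By Thomson's principle its energy is at least $\cR(x\leftrightarrow y;\cN)$.
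\end{proof}

The next lemma is all we will need to know about the law of $\cN$. Write $\Haf(z_1,\ldots,z_{2k})$ for the sum, over all pairings of $\{1,\ldots,2k\}$, of the product of $G_K(z_i,z_j)$ over the pairs $\{i,j\}$.

\begin{lemma}[Factorial moments]\label{lem:moments}
Let $Y$ be the number of $k$-tuples of distinct edges $e_1,\ldots,e_k$ of $\cN$ such that $e_i$ joins $u_i$ and $v_i$ for each $i$. Then
\[
G_K(x,y)\,\E_{x,y}Y\leq\bigl(1\wedge\Haf(x,y,u_1,v_1,\ldots,u_k,v_k)\bigr)\prod_{i=1}^k2K_{u_iv_i}.
\]
\end{lemma}

\begin{proof}
Split $Y$ into $4^k$ terms according to the colours and directions of the edges. Each term is a product of falling factorials of entries of $\bn$ and $\bn'$. Removing the chosen edges from the currents shows that $G_K(x,y)$ times its expectation equals
\[
\frac{Z^{\delta_x-\delta_y-b}}{Z^0}\cdot\frac{Z^{-b'}}{Z^0}\prod_{i=1}^k\frac{K_{u_iv_i}}2,
\]
where $b$ and $b'$ are the divergences of the chosen red and blue edges. The two ratios are spin correlations of complementary sublists of $(x,y,u_1,\ldots,v_k)$. Their product is at most $1$, and by Lemma~\ref{lem:classical}(ii) it is at most the sum over all pairings of the whole list.
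\end{proof}

\subsection{Long edges of the double current}\label{sec:edges}

In this section and the next we take $d=1$, fix an admissible pair $(\beta,n)$, and consider the model on $\Lambda_n$. Define a finite measure on triples $(x,y,\cN)$ by
\[
\nu=2^{-(1+\alpha)n}\sum_{x,y\in\Lambda_n}G_{\beta,\Lambda_n}(x,y)\,\delta_{(x,y)}\otimes\P_{x,y}.
\]
Its total mass is $T_n(\beta)$, and Proposition~\ref{prop:flow} says that
\begin{equation}\label{eq:nuR}
\beta T_n'(\beta)\geq\nu\bigl[\cR(x\leftrightarrow y;\cN)\bigr].
\end{equation}

By an \textbf{interval} we mean a set of integers $[s,t)$ with $0\leq s<t\leq n$, thought of as a range of dyadic scales. An edge \textbf{spans} $[s,t)$ at $z$ if it has an endpoint within distance $2^s$ of $z$ and has length at least $2^t$. An edge that spans an interval spans each of its subintervals, and an edge that spans several intervals spans their convex hull. A family of intervals $\mathcal I=(I_1,\ldots,I_k)$ is \textbf{realized} at $z$ if $\cN$ has edges $e_1,\ldots,e_k$ such that $e_i$ spans $I_i$ at $z$, and $e_i\neq e_j$ whenever $i\neq j$ and $I_i\cap I_j\neq\emptyset$. We define
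\[
\operatorname{cost}(\mathcal I)=|U_1|+\alpha|U_2|,
\]
where $U_l$ is the set of integers that lie in at least $l$ members of the family.

\begin{prop}\label{prop:intervals}
There is a constant $C_1\geq1$ such that
\[
\nu(\mathcal I\text{ is realized at }z)\leq C_1^{k+1}2^{-\operatorname{cost}(\mathcal I)}
\]
for every $z\in\Lambda_n$, every $k\geq0$, and every family $\mathcal I$ of $k$ intervals.
\end{prop}

It matters here that the prefactor is exponential in $k$, although the number of pairings in Lemma~\ref{lem:moments} is factorial. This is provided by the following elementary estimate.

\begin{lemma}[Sums over pairings]\label{lem:pairings}
For each $\Delta>0$ there is $C<\infty$ such that if $t_1\leq\cdots\leq t_{2q}$ are integers, no value occurring more than four times, then
\[
\sum_{\text{pairings}}\ \prod_{\text{pairs }\{i,j\}}2^{-\Delta|t_i-t_j|}\leq C^q\prod_{i=1}^q2^{-\Delta(t_{2i}-t_{2i-1})}.
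\]
\end{lemma}

\begin{proof}
Given a pairing, let $H_i$ be the number of pairs with exactly one element in $\{1,\ldots,i\}$. Then $H$ moves by steps $\pm1$, $H_{2q}=0$, and $H_i\geq1$ for odd $i$. There are at most $4^q$ possible sequences $H$, and each comes from at most $\prod_i(H_i+1)$ pairings. The total length of the pairing is
\[
\sum_{i<2q}H_i(t_{i+1}-t_i)\geq\sum_{i=1}^q(t_{2i}-t_{2i-1})+\sum_{i:\,t_{i+1}>t_i}(H_i-1)_+.
\]
For each $i$, the last index $i'$ with $t_{i'}=t_i$ satisfies $H_{i'}\geq H_i-3$, and each $i'$ arises from at most four $i$. The final sum is therefore at least $\frac14\sum_{i=1}^{2q}(H_i-4)_+$. The lemma follows because $(H+1)2^{-\Delta(H-4)_+/4}$ is bounded over $H\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:intervals}]
We first assume that no integer lies in three of the intervals $I_i=[s_i,t_i)$, and bound the measure of the event $E$ that they are spanned by \emph{distinct} edges. Let $\Delta=(1-\alpha)/2$, let $g(u)=\langle u\rangle^{-1+\alpha}$, and set
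\[
f_s(u)=2^{-(1+\alpha)s/2}\bigl(1+2^{-s}|u-z|\bigr)^{-1-\alpha}.
\]
Then $\|f_s\|_1\preceq2^{\Delta s}$ and $\|g*f_t\|_\infty\preceq2^{-\Delta t}$. By symmetry in $s$ and $t$ it follows that
\begin{equation}\label{eq:cov}
\sum_{u,v}f_s(u)g(u-v)f_t(v)\preceq2^{-\Delta|s-t|}.
\end{equation}
If $s<t$, $|u-z|\leq2^s$, and $|v-u|\geq2^t$, then $2^{t-1}\leq|v-z|\leq\frac32|v-u|$, and hence
\[
\beta J(v-u)\preceq2^{-(1+\alpha)(t-s)/2}f_s(u)f_t(v).
\]
Similarly, $2^{-(1+\alpha)n}\preceq f_n(x)f_n(y)$ for $x,y\in\Lambda_n$. We insert these bounds into Lemma~\ref{lem:moments}, bound each two-point function by Proposition~\ref{prop:pointwise}, and sum over all positions using \eqref{eq:cov}. This gives
\[
\nu(E)\leq C^{k+1}2^{-\frac{1+\alpha}2\sum_i|I_i|}\sum_{\text{pairings}}\ \prod_{\text{pairs }\{s,t\}}2^{-\Delta|s-t|},
\]
where the pairings are those of the list $(s_1,t_1,\ldots,s_k,t_k,n,n)$. No value occurs more than four times in this list. An integer $l$ has an odd number of entries at or below it exactly when $l\in U_1\setminus U_2$. Lemma~\ref{lem:pairings} therefore bounds the sum over pairings by $C^{k+1}2^{-\Delta(|U_1|-|U_2|)}$. Since $\sum_i|I_i|=|U_1|+|U_2|$, we obtain $\nu(E)\leq C^{k+1}2^{-|U_1|-\alpha|U_2|}$ for a larger constant $C$.

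Now let $\mathcal I$ be arbitrary, and suppose that it is realized by $e_1,\ldots,e_k$. To each distinct edge in this list attach the convex hull of the intervals assigned to it. These hulls cover $U_1$ at least once and $U_2$ at least twice. We thin them by sweeping through the integers from left to right with two slots. Whenever a slot is free and the current integer lies in a hull not yet used, we place that hull in the slot and keep it there until it ends. The portions of the hulls spent in a slot form a family $\mathcal I'$ of at most $k$ intervals, spanned by distinct edges, with no triple overlaps and with $\operatorname{cost}(\mathcal I')\geq\operatorname{cost}(\mathcal I)$.

All endpoints in $\mathcal I'$ are among the at most $2k$ endpoints in $\mathcal I$. The intervals in one slot are disjoint, and so are determined by their sets of left and right endpoints. There are thus at most $2^{8k}$ possibilities for $\mathcal I'$, and a union bound finishes the proof.
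\end{proof}

\subsection{Lower bounds on the resistance}\label{sec:resistance}

We now construct a random weight on the vertices that has small $\ell^2$ norm, but has total at least $1$ along every long path of $\cN$. The weight is a product over levels, each consisting of $M$ dyadic scales. On a given level, a path that uses no long edge must visit many places, and we charge a little to each. A path that does use a long edge must then escape from its endpoint, and we spread the charge over the many scales crossed in this escape. Products of this kind appear in work on combinatorial modulus and conformal dimension \cite{BK,Car}.

Fix integers $M\geq D\geq2$, to be chosen below. For $j\geq1$ with $jM\leq n$, put $k=(j-1)M$. A \textbf{pattern} of level $j$ is one of the following families of intervals, where $s,t\in\{0,\ldots,D\}$ and empty intervals are discarded:
\begin{align*}
&\text{type 1:}&&[k+2,\,k+s-1),&&\text{with value }2^{s+1-M};\\
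&\text{type 2:}&&[k+2,\,k+s-1)\ \text{ and }\ [k+t+2,\,k+D),&&\text{with value }D^{-1}\log_2(1+2^{s+1-t}).
\end{align*}
Patterns with different types or parameters are regarded as different. Let $w_j(z)$ be the largest value of a pattern of level $j$ realized at $z$, and define
\[
W_0(z)=1,\qquad W_j(z)=\prod_{i=1}^j7w_i(z).
\]

\begin{lemma}[Long paths are heavy]\label{lem:heavy}
Let $0\leq j\leq n/M$, let $\gamma$ be a self-avoiding path in $\cN$, and let $v$ be a vertex of $\gamma$ at distance more than $3\cdot2^{jM}$ from both of its endpoints. Then
\[
\sum_{z\in\gamma:\ |z-v|\leq3\cdot2^{jM}}W_j(z)\geq1.
\]
\end{lemma}

\begin{proof}
We induct on $j$, the case $j=0$ being trivial. Let $k=(j-1)M$ and $R=2^{k+M}$. We choose a vertex $u$ of $\gamma$, a direction of travel, and a non-decreasing function $\psi$ with $\psi(0)=0$ and $\psi(i_*)=1$, as follows.

\emph{Case 1: every edge of $\gamma$ with an endpoint within distance $R$ of $v$ has length less than $2^{k+D}$.} Take $u=v$, either direction, $i_*=2^M$, and $\psi(i)=1\wedge2^{-M}i$.

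\emph{Case 2: some edge $e$ of $\gamma$ of length at least $2^{k+D}$ has an endpoint $u$ within distance $R$ of $v$.} Take this $u$, the direction leading away from $e$, $i_*=2^D-1$, and $\psi(i)=1\wedge D^{-1}\log_2(i+1)$.

Call $\lfloor2^{-k}|z-u|\rfloor$ the \emph{shell} of $z$. Follow $\gamma$ from $u$ until it first reaches a shell of index at least $i_*$. This happens because the endpoints of $\gamma$ are more than $2R$ from $u$. Let $S$ be the set of shells from which this segment takes a step to a higher shell. For $i\in S$, let $i^+$ be the highest shell reached by such a step, let $e_i$ be an edge achieving it, and let $v_i$ be the endpoint of $e_i$ in shell $i$. The sets $[i,i^+)$ cover $[0,i_*)$, so that
\begin{equation}\label{eq:cover}
\sum_{i\in S}\bigl(\psi(i^+)-\psi(i)\bigr)\geq1.
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
\psi(i^+)-\psi(i)\leq w_j(z)\qquad\text{whenever $i\in S$ and }|z-v_i|\leq3\cdot2^k.
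\end{equation}
Define $s$ by $2^s\leq(i^+-i)\wedge2^D<2^{s+1}$. The edge $e_i$ has length more than $(i^+-i-1)2^k$, which is at least $2^{k+s-1}$ if $s\geq1$. It therefore spans $[k+2,k+s-1)$ at $z$ whenever this interval is non-empty. In Case 1 we have $i^+-i\leq2^D$, so $\psi(i^+)-\psi(i)\leq2^{s+1-M}$, which is the value of a realized pattern of type 1. In Case 2 define $t$ by $2^t\leq i+1<2^{t+1}$. Then $|u-z|\leq(i+4)2^k\leq2^{k+t+2}$, so $e$ spans $[k+t+2,k+D)$ at $z$ whenever this interval is non-empty. As $e\neq e_i$, the pattern of type 2 with parameters $s$ and $t$ is realized at $z$. Moreover,
\[
\psi(i^+)-\psi(i)=\frac1D\log_2\Bigl(1+\frac{(i^+\wedge i_*)-i}{i+1}\Bigr)\leq\frac1D\log_2(1+2^{s+1-t}).
\]
This proves \eqref{eq:claim}.

Each $v_i$ is within $2R$ of $v$, and is therefore more than $R>3\cdot2^k$ from the endpoints of $\gamma$. The induction hypothesis at the vertices $v_i$, together with \eqref{eq:cover} and \eqref{eq:claim}, gives
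\[
1\leq\sum_{i\in S}\ \sum_{z\in\gamma:\ |z-v_i|\leq3\cdot2^k}w_j(z)W_{j-1}(z).
\]
Every $z$ in this sum is within $3R$ of $v$. It appears at most seven times, because the $v_i$ lie in distinct shells. This completes the induction.
\end{proof}

\begin{lemma}[The weights are small]\label{lem:small}
The constants $M$ and $D$ can be chosen so that $\nu[W_j(z)^2]\preceq2^{-(M+1)j}$ for all $z\in\Lambda_n$ and $0\leq j\leq n/M$.
\end{lemma}

\begin{proof}
Patterns of different levels occupy disjoint ranges of scales. If one pattern from each of the levels $1,\ldots,j$ is realized at $z$, then so is their union, which has at most $2j$ members and whose cost is the sum of the costs. Bounding each maximum by a sum and applying Proposition~\ref{prop:intervals}, we get
\[
\nu[W_j(z)^2]\leq C_1(49C_1^2\Sigma)^j,\qquad\text{where}\qquad\Sigma=\sum_{\mathcal I}\operatorname{value}(\mathcal I)^2\,2^{-\operatorname{cost}(\mathcal I)}
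\]
is a sum over the patterns of a single level.

A pattern of type 1 has cost at least $s-3$. A pattern of type 2 covers all of $[k,k+D)$ except for at most $5+(t-s)_+$ integers, and covers at least $(s-t)_+-3$ integers twice. Its cost is thus at least $D-8-(t-s)_++\alpha(s-t)_+$. Writing $l=s-t$, we deduce that
\[
\Sigma\leq\sum_{s=0}^D4^{s+1-M}2^{3-s}+\frac{(D+1)2^{8-D}}{D^2}\sum_{l\in\Z}2^{(-l)_+-\alpha l_+}\log_2^2(1+2^{l+1})\preceq2^{-M}\Bigl(2^{D-M}+\frac{2^{M-D}}D\Bigr).
\]
Here the sum over $l$ converges since $\alpha>0$, and neither $C_1$ nor the implicit constant depends on $M$ or $D$. Taking first $M-D$ and then $D$ large, we can ensure that $49C_1^2\Sigma\leq2^{-M-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:derivative} for $d=1$]
By hypothesis, $\nu$ has mass $T_n(\beta)\geq a/(2\beta_c)$. Let $n_2$ be a large constant, suppose that $n\geq n_2$, and put $j=\lfloor(n-n_2)/M\rfloor$ and $\ell=3\cdot2^{jM}$. Consider the events
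\begin{align*}
E_1&=\{|x-y|\leq4\ell\},\\
E_2&=\{|x-y|>4\ell\text{ and an edge of $\cN$ joins $x+B(\ell)$ to $y+B(\ell)$}\},\\
E_3&=\{\text{some vertex has degree at least $n$ in $\cN$}\}.
\end{align*}
Proposition~\ref{prop:pointwise} gives $\nu(E_1)\preceq2^{-\alpha n}\ell^\alpha$. Combining it with the case $k=1$ of Lemma~\ref{lem:moments} and summing over $r=|x-y|$ gives
\[
\nu(E_2)\preceq2^{-\alpha n}\sum_{r>4\ell}r^{-1-\alpha}\bigl(\ell^{2\alpha}+\ell^2r^{2\alpha-2}\bigr)\preceq2^{-\alpha n}\ell^\alpha.
\]
Both bounds are $\preceq2^{-\alpha n_2}$. A vertex of degree at least $n$ is incident to at least $n!$ ordered $n$-tuples of distinct edges, so the case $k=n$ of Lemma~\ref{lem:moments} gives $\nu(E_3)\leq2^{3n}(4\beta_c\|J\|_1)^n/n!$. We may therefore choose $n_2$ and then $n_1\geq n_2$ so that the complement $\Omega$ of $E_1\cup E_2\cup E_3$ has $\nu(\Omega)\geq a/(4\beta_c)$ whenever $n\geq n_1$.

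On $\Omega$, every self-avoiding path from $x$ to $y$ has a vertex at distance more than $\ell$ from both. Give each edge $\{u,v\}$ of $\cN$ the length $W_j(u)+W_j(v)$. By Lemma~\ref{lem:heavy}, the distance from $x$ in this metric is a function on the component of $x$ that is $0$ at $x$ and at least $1$ at $y$. Its Dirichlet energy is at most $2n\|W_j\|_2^2$, where $\|W_j\|_2^2=\sum_{z\in\Lambda_n}W_j(z)^2$. Dirichlet's principle gives
\[
\cR(x\leftrightarrow y;\cN)\geq\frac1{2n\|W_j\|_2^2}\qquad\text{on }\Omega.
\]
By Lemma~\ref{lem:small}, $\nu[\|W_j\|_2^2]\preceq2^{n-(M+1)j}\preceq2^{-n/M}$. It follows from \eqref{eq:nuR} and Cauchy--Schwarz that
\[
\beta T_n'(\beta)\geq\frac{\nu(\Omega)^2}{2n\,\nu[\|W_j\|_2^2]}\succeq\frac{2^{n/M}}n,
\]
which proves the proposition with $\kappa=1/(2M)$.
\end{proof}

\subsection{Above the upper critical dimension}\label{sec:mf}

When $\alpha<d/2$, the error term in Lemma~\ref{lem:classical}(iii) is small on average for pairs $u,v$ at a large but fixed distance. Since such pairs interact directly, this is enough.

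\begin{proof}[Proof of Proposition~\ref{prop:derivative} for $\alpha<d/2$]
Let $L=2^n$, $G=G_{\beta,\Lambda_n}$, and $g(x)=\langle x\rangle^{-d+\alpha}$. Partition $\Lambda_n$ into cubes of side $\ell=2^{n_1}$, and write $u\sim v$ if $u$ and $v$ lie in the same cube. Set
\[
\Gamma(u,v)=\sum_{x,y\in\Lambda_n}\Cov\bigl(\cos(\theta_x-\theta_y),\cos(\theta_u-\theta_v)\bigr),
\]
which is non-negative and vanishes when $u=v$. Then
\[
L^{d+\alpha}T_n'(\beta)=\frac12\sum_{u,v\in\Lambda_n}J(v-u)\Gamma(u,v)\succeq\ell^{-d-\alpha}\sum_{u\sim v}\Gamma(u,v).
\]
Since $g*J\preceq g$, Proposition~\ref{prop:pointwise} gives $\widehat G(x,y)\preceq g(x-y)$. Also $g*g(x)\preceq\langle x\rangle^{2\alpha-d}$, because $\alpha<d/2$. Writing $S(u)=\sum_xG(x,u)$, Lemma~\ref{lem:classical}(iii) therefore implies that
\[
\Gamma(u,v)\geq\tfrac12S(u)S(v)-CL^{2\alpha}\langle u-v\rangle^{2\alpha-d}.
\]
Cauchy--Schwarz over the $(L/\ell)^d$ cubes gives $\sum_{u\sim v}S(u)S(v)\geq\ell^dL^{d+2\alpha}T_n(\beta)^2$. Consequently
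\[
\sum_{u\sim v}\Gamma(u,v)\geq\ell^dL^{d+2\alpha}\Bigl(\tfrac12T_n(\beta)^2-C'\ell^{2\alpha-d}\Bigr),
\]
where $C'$ does not depend on $\ell$. As $T_n(\beta)\geq a/(2\beta_c)$, taking $n_1$ to be a large constant gives $T_n'(\beta)\succeq L^\alpha$.
\end{proof}

\subsection{Consequences for the phase transition}

Both theorems now follow by integrating Proposition~\ref{prop:derivative}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<\beta<\beta_c$. If $n\geq n_1$ and $\beta T_n(\beta)\geq a$, then Proposition~\ref{prop:derivative} applies throughout $[\beta,\beta_c]$, and so
\[
(\beta_c-\beta)2^{\kappa n}\preceq T_n(\beta_c)\leq A/\beta_c.
\]
Hence there is an $n\geq n_1$ with $\beta T_n(\beta)<a$ and $2^n\preceq(\beta_c-\beta)^{-1/\kappa}$. Proposition~\ref{prop:criteria}(ii) and \eqref{eq:Tbound} then give
\begin{equation}\label{eq:final}
\chi(\beta)\preceq(\beta_c-\beta)^{-\alpha/\kappa}\qquad\text{and}\qquad G_\beta(x)\preceq(\beta_c-\beta)^{-(d+\alpha)/\kappa}\langle x\rangle^{-d-\alpha}.
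\end{equation}

Now let $\beta_c<\beta\leq2\beta_c$. If $n_1\leq n<n^*(\beta)-n_0$, then $(\beta',n)$ is admissible for every $\beta'\in[\beta_c,\beta]$, and $\beta'T_n(\beta')\geq a$ by Corollary~\ref{cor:critical}. Proposition~\ref{prop:derivative} and \eqref{eq:Tbound} give
\[
(\beta-\beta_c)2^{\kappa n}\preceq T_n(\beta)\leq A/\beta_c.
\]
It follows that $n^*(\beta)$ is finite, with $2^{n^*(\beta)}\preceq(\beta-\beta_c)^{-1/\kappa}$. Applying Proposition~\ref{prop:criteria}(i) at this scale yields
\[
m(\beta)^2\succeq(\beta-\beta_c)^{(d-\alpha)/\kappa}.
\]
Thus \eqref{eq:sub} and \eqref{eq:super} hold with $p=(d+\alpha)/\kappa$. Finally, $m$ is non-decreasing and $m(\beta_c)=0$, so $m(\beta)>0$ exactly when $\beta>\beta_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
The upper bound is \eqref{eq:final} with $\kappa=\alpha$. For the lower bound, let $\beta<\beta_c$, let $\beta'>\beta$, and for finite $\Lambda$ put $X=\max_x\sum_yG_{\beta',\Lambda}(x,y)$. Lemma~\ref{lem:classical}(i) gives $X\leq\chi(\beta)+(\beta'-\beta)\|J\|_1\chi(\beta)X$. Hence $\chi(\beta')$ is finite whenever $(\beta'-\beta)\|J\|_1\chi(\beta)<1$, which forces $(\beta_c-\beta)\chi(\beta)\geq1/\|J\|_1$.
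\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II. \emph{Comm. Math. Phys.} 86, 1982.

\bibitem{ABF} M.~Aizenman, D.~J. Barsky, and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem{BK} M.~Bourdon and B.~Kleiner. Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups. \emph{Groups Geom. Dyn.} 7, 2013.

\bibitem{Bri} J.~Bricmont. The Gaussian inequality for multicomponent rotators. \emph{J. Stat. Phys.} 17, 1977.

\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich, and T.~Spencer. The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.} 83, 1982.

\bibitem{Car} M.~Carrasco Piaggio. Conformal dimension and canonical splittings of hyperbolic groups. \emph{Geom. Funct. Anal.} 24, 2014.

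\bibitem{DFH} J.~Ding, Z.~Fan, and L.-J. Huang. Polynomial lower bound on the effective resistance for the one-dimensional critical long-range percolation. arXiv:2405.03460.

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.

\bibitem{DCT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.

\bibitem{Dyson} F.~J. Dyson. Existence of a phase-transition in a one-dimensional Ising ferromagnet. \emph{Comm. Math. Phys.} 12, 1969.

\bibitem{vEL} D.~van Engelenburg and M.~Lis. An elementary proof of phase transition in the planar XY model. \emph{Comm. Math. Phys.} 399, 2023.

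\bibitem{FMN} M.~E. Fisher, S.-k. Ma, and B.~G. Nickel. Critical exponents for long-range interactions. \emph{Phys. Rev. Lett.} 29, 1972.

\bibitem{Fro} J.~Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions. \emph{Nuclear Phys. B} 200, 1982.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon. Phase transitions and reflection positivity. I. General theory and long range lattice models. \emph{Comm. Math. Phys.} 62, 1978.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81, 1981.

\bibitem{Gin} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16, 1970.

\bibitem{H21} T.~Hutchcroft. The critical two-point function for long-range percolation on the hierarchical lattice. arXiv:2103.17013.

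\bibitem{H24} T.~Hutchcroft. Pointwise two-point function estimates and a non-perturbative proof of conditional critical exponent values for long-range percolation. arXiv preprint, 2024.

\bibitem{Kos} J.~M. Kosterlitz. Phase transitions in long-range ferromagnetic chains. \emph{Phys. Rev. Lett.} 37, 1976.

\bibitem{KP} H.~Kunz and C.-E. Pfister. First order phase transition in the plane rotator ferromagnetic model in two dimensions. \emph{Comm. Math. Phys.} 46, 1976.

\bibitem{Lieb} E.~H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem{LSW} M.~Lohmann, G.~Slade, and B.~C. Wallace. Critical two-point function for long-range $O(n)$ models below the upper critical dimension. \emph{J. Stat. Phys.} 169, 2017.

\bibitem{MW} N.~D. Mermin. Absence of ordering in certain classical systems. \emph{J. Math. Phys.} 8, 1967.

\bibitem{PV} C.~Panagiotis and W.~Veitch. Subcritical sharpness for real-valued spin models. arXiv:2605.31344.

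\bibitem{Riv} V.~Rivasseau. Lieb's correlation inequality for plane rotors. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem{Simon} B.~Simon. Absence of continuous symmetry breaking in a one-dimensional $n^{-2}$ model. \emph{J. Stat. Phys.} 26, 1981.

\bibitem{Slade} G.~Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. \emph{Comm. Math. Phys.} 358, 2018.

\bibitem{Tok} Y.~Tokushige. Graphical proof of Ginibre's inequality. arXiv:2406.08944.

\bibitem{Short} \emph{A short proof of exponential decay in two-dimensional $O(N)$ models.} Preprint, arXiv:2612.44513.

\end{thebibliography}
}

\end{document}
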